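\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[DIV14]{typearea}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{A quenched strong invariance principle\\ with logarithmic rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

\noindent We obtain the optimal almost sure error $O(\log n)$ of Koml\'os, Major and Tusn\'ady for sums of dependent random vectors, under an ${\mathbb L}^1$ projective criterion on conditional characteristic functions. The approximating Gaussian walk is independent of the past, so the result is quenched. The criterion holds whenever a spectral gap can be perturbed analytically. This gives the rate $O(\log n)$, in any dimension, for contracting non irreducible Markov chains started at any point, and for H\"older observables of Axiom A diffeomorphisms and dispersing billiards. The proof rests on a backward construction which turns the dependent sums into a random walk.

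\begin{center}\textbf{R\'esum\'e}\end{center}

\noindent Nous obtenons l'erreur presque s\^ure optimale $O(\log n)$ de Koml\'os, Major et Tusn\'ady pour des sommes de vecteurs al\'eatoires d\'ependants, sous un crit\`ere projectif portant sur les fonctions caract\'eristiques conditionnelles. La marche gaussienne construite est ind\'ependante du pass\'e. Le r\'esultat s'applique \`a des cha\^ines de Markov non irr\'eductibles et aux syst\`emes dynamiques hyperboliques.

\section{Introduction}

Let $S_n=f(\xi_1)+\cdots+f(\xi_n)$ be a centered additive functional of a Markov chain with invariant probability $\pi$. A limit theorem for $S_n$ is called quenched when it holds from $\pi$-almost every starting point. For Harris recurrent chains, regeneration reduces most such questions to the independent case. Without irreducibility this tool is lost, and the stationary central limit theorem need not be quenched (Derriennic and Lin (2001)). Dedecker, Merlev\`ede and Peligrad (2014) replaced irreducibility by the projective condition $\sum_k\pi(|fP^kf|)<\infty$, where $P$ is the transition operator, and proved that it implies the quenched weak invariance principle. Further criteria are given in Barrera {\it et al.} (2016). These theorems do not say how close $S_n$ is to a Gaussian path. Here we ask whether, without irreducibility and from a given starting point, it can be as close as in the independent case.

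For independent and identically distributed (i.i.d.) variables with an exponential moment, Koml\'os, Major and Tusn\'ady (1975, 1976) constructed a Gaussian random walk $W_n$ such that
\begin{equation}\label{kmt}
S_n-W_n=O(\log n)\quad\text{almost surely.}
\end{equation}
By B\'artfai (1966), this rate cannot be improved unless the variables are Gaussian. The extension to vectors is due to Einmahl (1989) and Zaitsev (1998). Merlev\`ede and Rio (2015) proved \eqref{kmt}, by regeneration, for bounded real functions of irreducible, aperiodic and geometrically ergodic chains.

In the non irreducible setting, which contains the chains associated to expanding maps, the rate has been improved in several stages. After the work of Philipp and Stout (1975), Denker and Philipp (1984) and Melbourne and Nicol (2005, 2009), Gou\"ezel (2010) reached $o(n^{1/4+\varepsilon})$ in any dimension under a spectral hypothesis. Berkes, Liu and Wu (2014) obtained $o(n^{1/p})$, $p>2$, for functions of i.i.d. sequences, and Karmakar and Wu (2020) treated vectors. Korepanov (2018) deduced the rate $o(n^\varepsilon)$ for Young towers with exponential tails. For real H\"older observables of quickly mixing nonuniformly expanding maps, Cuny {\it et al.} (2020) obtained $O((\log n)^a)$ with $a\geq2$. As far as we know, \eqref{kmt} has remained open even for H\"older observables of the doubling map.

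In this paper we prove \eqref{kmt}, in quenched form and in any dimension, under a projective criterion (Theorem \ref{mainth}). The criterion follows from the usual hypotheses of the analytic spectral method. It needs neither regeneration, nor a representation by i.i.d. innovations, nor any non-lattice assumption. In Section \ref{appli} we apply it to Markov chains, products of random matrices and hyperbolic dynamical systems. We also obtain the rate $O((\log n)^2)$ for bounded, geometrically strongly mixing sequences. The criterion requires exponential estimates, so it does not cover the intermittent maps studied by Dedecker {\it et al.} (2014).

The main step is Proposition \ref{peel}. Usual blocking arguments create independence by discarding or freezing some of the variables. We do neither. We start from the final value of the sum and remove independent increments from it, going backward in time. What remains at each step has the conditional law of the sum one block ahead, and so stays close to the true path. This is related to the intertwining couplings of Rogers and Pitman (1981) and Diaconis and Fill (1990). Its error is estimated through characteristic functions, as in Berkes and Philipp (1979) and Gou\"ezel (2010). The resulting random walk is then coupled with a Gaussian one in Section \ref{NA}, by the dyadic scheme of Koml\'os, Major and Tusn\'ady.

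\section{Results}

Let $(\F_k)_{k\geq0}$ be a filtration on $(\Omega,\mathcal A,\PP)$, and write $\E_k$ for the conditional expectation given $\F_k$. Let $(X_k)_{k\geq1}$ be an adapted sequence with values in $\R^d$, not necessarily stationary. Set
$$
S_{k,n}=X_{k+1}+\cdots+X_{k+n},\qquad S_n=S_{0,n},\qquad
\varphi_{k,n}(t)=\E_k\big(e^{i\langle t,S_{k,n}\rangle}\big),
$$
where $\langle z,x\rangle=\sum_jz_jx_j$, also for complex vectors. Enlarging $\Omega$ if needed, we assume that it carries a sequence of independent uniform variables, independent of $\bigvee_k\F_k$. We call them \emph{auxiliary variables}. A \emph{Gaussian walk} with covariance $\Sigma$ is the sequence of partial sums of i.i.d. $\mathcal N(0,\Sigma)$ vectors. The letters $C$ and $c$ denote positive constants which may change from line to line.

\begin{thm}\label{mainth}
Let $\Lambda$ be holomorphic in a neighbourhood of $0$ in $\C^d$, real at real points, with $\Lambda(0)=0$. Assume that there exist $r>0$, $A\geq1$ and $\rho\in(0,1)$ such that, for all $k\geq0$, $n\geq1$ and $t\in\R^d$ with $|t|\leq r$,
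\begin{equation}\label{cond}
\big\|\varphi_{k,n+1}(t)-e^{\Lambda(it)}\varphi_{k,n}(t)\big\|_1\leq A\rho^n
\end{equation}
and
\begin{equation}\label{mom}
\E\big(e^{r|S_{k,n}|}\big)\leq A^n .
\end{equation}
Let $v=\nabla\Lambda(0)$ and $\Sigma=\nabla^2\Lambda(0)$. Then $\Sigma$ is nonnegative definite, and the following assertions hold.
\begin{enumerate}
\item There exists a Gaussian walk $W$ with covariance $\Sigma$, independent of $\F_0$, such that
$$|S_n-nv-W_n|=O(\log n)\quad\text{almost surely.}$$
\item There exist $C,c>0$ with the following property. For each $n\geq2$ and each $x\geq0$, there is a Gaussian walk $W$ with covariance $\Sigma$, independent of $\F_0$, such that
$$\PP\Big(\max_{k\leq n}|S_k-kv-W_k|>C\log n+x\Big)\leq Ce^{-cx}.$$
\end{enumerate}
\end{thm}

In Item 2 the walk may depend on both $n$ and $x$. In this respect the statement is weaker than the exponential inequality known in the i.i.d. case.

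Since $W$ is independent of $\F_0$, it is still a Gaussian walk under the conditional law given $\F_0$. Item 1 therefore holds for almost every past. For a stationary Markov chain and $X_k=f(\xi_k)$, put $P_zg=P(e^{\langle z,f\rangle}g)$. Condition \eqref{cond} then reads
$$\pi\big(|P_{it}^{n+1}1-e^{\Lambda(it)}P_{it}^n1|\big)\leq A\rho^n,$$
and the approximation holds from $\pi$-almost every point. The theorem may also be applied directly to the chain started at a prescribed point.

Item 2 gives a rate in the quenched weak invariance principle.

\begin{cor}
Let $B_n$ be the polygonal line on $[0,1]$ with $B_n(k/n)=n^{-1/2}(S_k-kv)$. Under the assumptions of Theorem \ref{mainth}, the Prokhorov distance between the conditional law of $B_n$ given $\F_0$ and the law of the Brownian motion with covariance $\Sigma$ is almost surely $O(n^{-1/2}\log n)$.
\end{cor}

\noindent\textbf{Proof.} Take $x=3c^{-1}\log n$ in Item 2, and let $E_n$ be the exceptional event. Then $\sum_n n\PP(E_n)<\infty$, so $\PP(E_n|\F_0)=o(1/n)$ almost surely. The polygonal line built on $W$ is independent of $\F_0$, and its law is within $O(n^{-1/2}\log n)$ of that of the Brownian motion. $\square$

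\begin{rmk}
The rate of Item 1 is optimal for every bounded sequence with $\Sigma\neq0$, by the classical Erd\H os--R\'enyi argument. Suppose that $v=0$ and $|X_k|\leq1$, and let $l=\lfloor\varepsilon\log n\rfloor$. If $\varepsilon$ is small, an increment of $W$ over $l$ steps has norm larger than $2l$ with probability at least $n^{-1/2}$. By the Borel--Cantelli lemma, almost surely for all large $n$, this happens for one of $\lfloor n/l\rfloor$ disjoint increments. Hence $\max_{k\leq n}|S_k-W_k|\geq l/2$, whatever the coupling.
\end{rmk}

\section{Applications}\label{appli}

Let $(\xi_k)_{k\geq0}$ be an adapted sequence with values in a measurable space $E$. Suppose that the conditional law of $(\xi_{k+1},X_{k+1})$ given $\F_k$ is a fixed kernel evaluated at $\xi_k$, and let
$$P_zg(x)=\E\big(e^{\langle z,X_1\rangle}g(\xi_1)\,\big|\,\xi_0=x\big).$$

\begin{defn}
We say that the spectral method applies if there is a complex Banach space $\mathcal B$ of measurable functions on $E$ (or of classes of functions), containing the constants, such that
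\begin{itemize}
\item[(a)] $\sup_k\E|g(\xi_k)|\leq C\|g\|_{\mathcal B}$ for all $g\in\mathcal B$;
\item[(b)] near $z=0$, the $P_z$ form a holomorphic family of bounded operators on $\mathcal B$;
\item[(c)] $P_0^n$ converges in operator norm to a projection onto the constants.
\end{itemize}
\end{defn}

\begin{cor}\label{corspec}
If the spectral method applies, then the conclusions of Theorem \ref{mainth} hold, with $v=\lim n^{-1}\E(S_n)$ and $\Sigma=\lim n^{-1}\mathrm{Cov}(S_n)$.
\end{cor}

\noindent\textbf{Proof.} By (c), $1$ is a simple eigenvalue of $P_0$, and the rest of the spectrum lies in a smaller disc. Analytic perturbation theory (see Hennion and Herv\'e (2001)) gives, for $z$ near $0$,
$$P_z^n=e^{n\Lambda(z)}\Pi_z+R_z^n,\qquad \|R_z^n\|\leq C\rho^n,\quad \rho<1,$$
where $\Lambda$ and the rank one projections $\Pi_z$ are holomorphic, and $\Lambda(0)=0$. Therefore $\|P_z^{n+1}1-e^{\Lambda(z)}P_z^n1\|_{\mathcal B}\leq C\rho^n$. Since $\E_k(e^{\langle z,S_{k,n}\rangle})=P_z^n1(\xi_k)$, (a) yields \eqref{cond}. Taking for $z$ small real multiples of the basis vectors, we get \eqref{mom}. Finally,
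$$\E\big(e^{\langle z,S_n\rangle}\big)=e^{n\Lambda(z)}\,\E(\Pi_z1(\xi_0))+O(\rho^n),$$
and $\E(\Pi_z1(\xi_0))$ is close to $1$. Thus $n^{-1}\log\E(e^{\langle z,S_n\rangle})$ converges to $\Lambda(z)$ uniformly near $0$. This shows that $\Lambda$ is real at real points, and identifies $v$ and $\Sigma$. $\square$

\medskip

Here are four examples. In the first three, $X_k=f(\xi_k)$ takes its values in $\R^d$.

\begin{enumerate}
\item \emph{Contracting chains.} Let $E$ be a bounded metric space, and assume that $\mathrm{Lip}(P^ng)\leq C\kappa^n\mathrm{Lip}(g)$ for some $\kappa<1$. Take for $\mathcal B$ the algebra of Lipschitz functions. The oscillation of $P^ng$ decays geometrically, which gives (c). So \eqref{kmt} holds for every centered Lipschitz $f$, from \emph{every} starting point. A non irreducible instance is $\xi_{k+1}=(\xi_k+\varepsilon_{k+1})/2$ with i.i.d. Bernoulli variables $\varepsilon_k$, which is the chain associated to the doubling map.

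\item \emph{$\rho$-mixing chains.} If $\|P^n-\pi\|\to0$ on ${\mathbb L}^2(\pi)$ and $f$ is bounded and centered, take $\mathcal B={\mathbb L}^2(\pi)$ and the stationary chain. Then \eqref{kmt} holds from $\pi$-almost every point.

\item \emph{$V$-uniformly ergodic chains.} For bounded $f$, take $\mathcal B=\{g:\sup|g|/V<\infty\}$. This extends to vectors the almost sure rate of Merlev\`ede and Rio (2015).

\item \emph{Products of random matrices.} Let $(\Gamma_k)$ be i.i.d. invertible real matrices, with $\E(\|\Gamma_1\|^\varepsilon+\|\Gamma_1^{-1}\|^\varepsilon)<\infty$ for some $\varepsilon>0$. Assume that the support of their law generates a strongly irreducible and proximal semigroup. Le Page (1982) proved (b) and (c) for the norm cocycle, on H\"older functions of small exponent on the projective space (see Bougerol and Lacroix (1985), Chapter V). Hence, for every unit vector $x$, $\log|\Gamma_n\cdots\Gamma_1x|-nv$ is almost surely within $O(\log n)$ of a Gaussian walk, where $v$ is the top Lyapunov exponent.
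\end{enumerate}

\subsection{Application to dynamical systems}

Let $T$ preserve a probability $\pi$ on $E$. Its transfer operator $L$ is defined by $\pi(g\cdot h\circ T)=\pi(Lg\cdot h)$. The next statement is proved in Section \ref{proofdyn}.

\begin{cor}\label{cordyn}
Let $\mathcal B$ be a Banach space which contains the constants and is continuously embedded in ${\mathbb L}^1(\pi)$. Assume that $L$ is bounded on $\mathcal B$, and that $L^n$ converges in norm to $g\mapsto\pi(g)$. Let $f:E\to\R^d$ be bounded and centered, and assume that multiplication by each coordinate of $f$ is bounded on $\mathcal B$. Then there is a Gaussian walk $W$ on $E\times[0,1]$ such that
\begin{equation}\label{dyn}
\sum_{k=0}^{n-1}f\circ T^k-W_n=O(\log n)\quad\text{almost surely.}
\end{equation}
\end{cor}

Invertible systems reduce to this case in the usual way.

\begin{cor}
Let $(T,\pi)$ be one of the following:
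\begin{itemize}
\item a mixing basic set of an Axiom A diffeomorphism, with the equilibrium state of a H\"older potential;
\item a system modelled by an aperiodic tower with exponential tails in the sense of Young (1998), with its SRB measure.
\end{itemize}
Then \eqref{dyn} holds, on an extension of the probability space, for every centered H\"older function $f$ with values in $\R^d$.
\end{cor}

\noindent\textbf{Proof.} We use two known facts. First, on the two-sided shift or on the tower, the lift of $f$ can be written $\bar f+\chi-\chi\circ T$. Here $\chi$ is bounded, and $\bar f$ is a function on the expanding quotient, bounded and Lipschitz for a symbolic metric (Bowen (1975), Melbourne and Nicol (2005)). Second, the transfer operator of the quotient has a spectral gap on the Lipschitz functions, with exponential weights in the case of a tower (Parry and Pollicott (1990), Young (1998)). Multiplication by $\bar f$ is bounded on these spaces, so Corollary \ref{cordyn} applies to $\bar f$. The coboundary changes the sums by a bounded amount. $\square$

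\medskip

The second case contains the collision maps of planar dispersing billiards with finite horizon (Young (1998)).

\subsection{Application to strongly mixing sequences}

For a stationary sequence $(X_k)_{k\in\mathbb Z}$, let $\F_k=\sigma(X_j,j\leq k)$ and
$$\alpha(\ell)=\sup\big\{|\PP(U\cap V)-\PP(U)\PP(V)|:U\in\F_0,\ V\in\sigma(X_j,j\geq\ell)\big\}.$$

\begin{cor}\label{cormix}
Let $(X_k)$ be stationary, bounded and centered, with $\alpha(\ell)\leq Ce^{-c\ell}$. Assume that $\Sigma=\sum_{k\in\mathbb Z}\E(X_0X_k^{\top})$ is positive definite. Then there is a Gaussian walk $W$ with covariance $\Sigma$, independent of $\F_0$, such that $S_n-W_n=O((\log n)^2)$ almost surely. If $\alpha(\ell)=0$ for some $\ell$, the rate is $O(\log n)$.
\end{cor}

The published rates that we know for general strongly mixing sequences are powers of $n$; see for instance Merlev\`ede and Rio (2012). We do not claim that the exponent $2$ is optimal. The proof is given in Section \ref{proofmix}.

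\section{Some general results}

\subsection{A coupling with a random walk}

Fix positive integers $m$ and $N$. Let $Z$ be an $\mathcal N(0,m\Id)$ vector built from an auxiliary variable. Denote by $\mu_k$ and $\mu_k'$ regular conditional laws, given $\F_{km}$, of
$$S_{km,m}+Z\qquad\text{and}\qquad S_{km,2m}+Z$$
respectively. We write $\|\cdot\|$ for the total variation norm. The next proposition makes no assumption on the dependence.

\begin{prop}\label{peel}
Let $\nu$ be a probability on $\R^d$. There exist random vectors $Y_1,\dots,Y_N$ and $V_0,\dots,V_N$, measurable with respect to $\F_{(N+1)m}$ and auxiliary variables, such that
\begin{itemize}
\item[(i)] $Y_1,\dots,Y_N$ are i.i.d. with law $\nu$, and independent of $\F_0$;
\item[(ii)] the conditional law of $V_k$ given $\F_{km}$ is $\mu_k$;
\item[(iii)] outside an event of probability at most $\sum_{k=0}^{N-1}\E\|\mu_k'-\mu_k*\nu\|$,
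$$S_{km}+V_k=V_0+Y_1+\cdots+Y_k\qquad\text{for all }k\leq N.$$
\end{itemize}
\end{prop}

\noindent\textit{Proof of Proposition \ref{peel}.} Because of $Z$, the measures $\mu_k$, $\mu_k'$ and $\mu_k*\nu$ have positive densities. We denote them by $f_k$, $h_k'$ and $h_k$; they are $\F_{km}\otimes\mathrm{Borel}$ measurable. Let $U_0,\dots,U_{N-1}$ be fresh auxiliary variables. We proceed by backward induction, starting from $V_N=S_{Nm,m}+Z$.

Let $k<N$. Suppose that $V_{k+1}$ has been constructed without using $U_0,\dots,U_k$, and that it satisfies (ii). Put
$$R_k=S_{km,m}+V_{k+1}.$$
The vector $S_{km,m}$ is $\F_{(k+1)m}$-measurable. So, given $\F_{(k+1)m}$, $R_k$ has the same law as $S_{km,2m}+Z$. Consequently its conditional law given $\F_{km}$ is $\mu_k'$.

We now use $U_k$ to make two successive draws. First, let $R_k^*=R_k$ with probability $\min(1,h_k(R_k)/h_k'(R_k))$, and otherwise draw $R_k^*$ from the density proportional to $(h_k-h_k')_+$. Given $\F_{km}$, $R_k^*$ has law $\mu_k*\nu$, and
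$$\PP(R_k^*\neq R_k)\leq\E\|\mu_k'-\mu_k*\nu\|.$$
Second, draw $Y_{k+1}$ from the probability $f_k(R_k^*-y)\,\nu(dy)/h_k(R_k^*)$, and set $V_k=R_k^*-Y_{k+1}$. By Bayes' formula,
\begin{equation}\label{product}
\text{the conditional law of $(V_k,Y_{k+1})$ given $\F_{km}$ is $\mu_k\otimes\nu$.}
\end{equation}
This proves (ii) at rank $k$, and the induction continues.

By construction, $(V_k,Y_{k+1})$ is measurable with respect to $\F_{km}\vee\sigma(R_k,U_k)$. It follows that $Y_1,\dots,Y_k$ are measurable with respect to
$$\F_{km}\vee\sigma(V_k,U_0,\dots,U_{k-1}).$$
By \eqref{product}, and since $U_0,\dots,U_{k-1}$ are not used in the construction of $(V_k,Y_{k+1})$, the vector $Y_{k+1}$ is independent of this $\sigma$-algebra. This proves (i).

Finally, on $\{R_k^*=R_k\}$ we have $S_{(k+1)m}+V_{k+1}=S_{km}+V_k+Y_{k+1}$. This proves (iii). $\square$

\subsection{Gaussian approximation on a finite time interval}

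Let $\mathcal H(r,K)$ be the set of holomorphic functions $\Lambda$ on $\{z\in\C^d:|z|<r\}$ which are real at real points and satisfy
$$|\Lambda|\leq K,\qquad\Lambda(0)=0,\qquad\nabla\Lambda(0)=0,\qquad\Sigma:=\nabla^2\Lambda(0)\geq K^{-1}\Id .$$

\begin{prop}\label{finite}
Let $\Lambda\in\mathcal H(r,K)$ or $\Lambda\equiv0$. Let $n,m\geq1$ and $\varepsilon>0$. Assume that $(X_k)_{1\leq k\leq n}$ is adapted and that
\begin{align}
\big\|\varphi_{k,2m}(t)-e^{m\Lambda(it)}\varphi_{k,m}(t)\big\|_1&\leq\varepsilon&&\text{for $|t|<r$ and $k+2m\leq n$,}\label{H1}\\
\PP(|S_{k,l}|>Km)&\leq\varepsilon&&\text{for $l\leq2m$ and $k+l\leq n$.}\label{H2}
\end{align}
Then there is a Gaussian walk $(W_k)_{k\leq n}$ with covariance $\Sigma=\nabla^2\Lambda(0)$, independent of $\F_0$ and measurable with respect to $\F_n$ and auxiliary variables, such that
$$\PP\Big(\max_{k\leq n}|S_k-W_k|>Cm\Big)\leq Cn^C(\varepsilon+e^{-cm}).$$
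The constants $C$ and $c$ depend only on $d$, $r$ and $K$.
\end{prop}

\noindent\textit{Proof of Proposition \ref{finite}.} Enlarging $C$, we may assume that $m$ is larger than the constant $m_0$ of Theorem \ref{thNA} below. If $n<2m$, any Gaussian walk built from auxiliary variables is suitable, by \eqref{H2} and the Gaussian tail bound. So assume that $N=\lfloor n/m\rfloor-1\geq1$. Let $\nu$ be the law $\nu_m$ of Theorem \ref{thNA}. If $\Lambda\equiv0$, take instead $\nu=\delta_0$, for which the conclusions of that theorem are trivial.

For $k<N$, the density $h_k'-h_k$ of $\mu_k'-\mu_k*\nu$ has Fourier transform
$$e^{-m|t|^2/2}\big(\varphi_{km,2m}(t)-\hat\nu(t)\varphi_{km,m}(t)\big).$$
For $|t|\leq r_1$, the bracket has ${\mathbb L}^1$ norm at most $\varepsilon+Ce^{-cm}$, by \eqref{H1} and \eqref{NA1}. For the other values of $t$, it is bounded by $2$. Fourier inversion gives
$$\E\sup_x|h_k'(x)-h_k(x)|\leq C(\varepsilon+e^{-cm}).$$
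By \eqref{H2} and \eqref{NA1}, the expected masses of $\mu_k'$ and $\mu_k*\nu$ outside a ball of radius $Cm$ satisfy the same bound. Hence
$$\E\|\mu_k'-\mu_k*\nu\|\leq Cm^d(\varepsilon+e^{-cm}).$$

Apply Proposition \ref{peel}. By (ii) and \eqref{H2}, $\PP(|V_k|>(K+1)m)\leq\varepsilon+Ce^{-cm}$. Since $m\leq n$, we obtain
$$\PP\Big(\max_{k\leq N}|S_{km}-(Y_1+\cdots+Y_k)|>2(K+1)m\Big)\leq Cn^{d+1}(\varepsilon+e^{-cm}).$$
Using auxiliary variables, draw $(G_1,\dots,G_N)$ from its conditional law given $(Y_1,\dots,Y_N)$ in the coupling of Theorem \ref{thNA}. Then draw $(W_k)_{k\leq n}$ from the law of a Gaussian walk conditioned on $W_{km}=G_1+\cdots+G_k$ for $k\leq N$. The result is a Gaussian walk, and it is independent of $\F_0$ because $(Y_1,\dots,Y_N)$ is. With \eqref{NA2}, this gives the announced bound at the times $km$, $k\leq N$.

Any other time $j\leq n$ can be written $km+l$, with $k\leq N$ and $l<2m$. It remains to use \eqref{H2}, the inequality $\PP(|W_{km+l}-W_{km}|>m)\leq Ce^{-cm}$, and a union bound. $\square$

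\section{Proof of Theorem \ref{mainth} and of its corollaries}

\subsection{Proof of Theorem \ref{mainth}}\label{proofmain}

Replacing $X_k$ by $X_k-v$ and $\Lambda(z)$ by $\Lambda(z)-\langle z,v\rangle$, we may assume that $v=0$.

\medskip

\noindent\textit{Step 1: degenerate directions.} Let $u\in\R^d$ be such that $z\mapsto\Lambda(zu)$ is not identically zero. Write $\Lambda(zu)=\kappa z^p+O(z^{p+1})$, with $\kappa\neq0$ real and $p\geq2$. Fix $s\in\R$ and let $t_n=sn^{-1/p}u$. Then $n\Lambda(it_n)\to\kappa(is)^p$, so the numbers $e^{j\Lambda(it_n)}$, $j\leq n$, are bounded. Taking expectations in \eqref{cond} and iterating, we get, for fixed $l$ and large $n$,
$$\big|\E(e^{i\langle t_n,S_n\rangle})-e^{(n-l)\Lambda(it_n)}\E(e^{i\langle t_n,S_l\rangle})\big|\leq C_s\rho^l .$$
Let $n$ and then $l$ tend to infinity. By L\'evy's theorem, $\exp(\kappa(is)^p)$ is a characteristic function. A characteristic function is bounded, and it is constant if it equals $1+o(s^2)$ at the origin. Hence $p=2$ and $\kappa>0$.

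Thus $\Sigma$ is nonnegative definite, and $\Lambda(zu)\equiv0$ for $u\in\ker\Sigma$. The assumptions are inherited by orthogonal projections of $(X_k)$. Treating separately the projection on the range of $\Sigma$ and each coordinate in its kernel, we may assume that $\Lambda\in\mathcal H(r,K)$ or $\Lambda\equiv0$. After decreasing $r$, we also have $|e^{\Lambda(it)}|\leq1$ for $|t|\leq r$.

\medskip

\noindent\textit{Step 2: proof of Item 2.} Summing \eqref{cond} from $m$ to $2m-1$ gives \eqref{H1}, with the bound $A\rho^m/(1-\rho)$. By \eqref{mom}, the probability in \eqref{H2} is at most $A^{2m}e^{-rKm}$, which is less than $e^{-m}$ if $K$ is large enough. So Proposition \ref{finite} applies for all $n$ and $m$, and gives
\begin{equation}\label{allm}
\PP\Big(\max_{k\leq n}|S_k-W_k|>Cm\Big)\leq Cn^Ce^{-cm}.
\end{equation}
Item 2 follows by choosing $m=\lceil Cc^{-1}\log n+x/C\rceil$.

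\medskip

\noindent\textit{Step 3: proof of Item 1.} Let $n_0=0$ and $n_j=2^{2^j}$ for $j\geq1$. The assumptions are uniform in $k$. Hence \eqref{allm} applies to the variables with indices in $(n_{j-1},n_j]$, with the same constants and with $\F_{n_{j-1}}$ in place of $\F_0$. Take $m=\lceil C'2^j\rceil$ with $C'$ large, and use disjoint families of auxiliary variables for different values of $j$. We obtain Gaussian walks $W^{(j)}$ such that
\begin{equation}\label{blocks}
\PP\Big(\max_{k\leq n_j-n_{j-1}}\big|S_{n_{j-1},k}-W^{(j)}_k\big|>C2^j\Big)\leq C/n_j .
\end{equation}
The walk $W^{(j)}$ is independent of the $\sigma$-algebra generated by $\F_{n_{j-1}}$ and the auxiliary variables of the previous blocks. This $\sigma$-algebra contains $\F_0$ and makes $W^{(1)},\dots,W^{(j-1)}$ measurable. Putting the increments of the $W^{(j)}$ end to end, we thus get a Gaussian walk $W$ independent of $\F_0$.

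By \eqref{blocks} and the Borel--Cantelli lemma, almost surely, for $n_{j-1}<n\leq n_j$,
$$|S_n-W_n|\leq O(1)+C\sum_{i\leq j}2^i=O(\log n).\qquad\square$$

\subsection{Proof of Corollary \ref{cordyn}}\label{proofdyn}

The operators $L_zg=L(e^{\langle z,f\rangle}g)$ form a holomorphic family on $\mathcal B$. As in the proof of Corollary \ref{corspec}, we get a function $\Lambda$, with $\nabla\Lambda(0)=\pi(f)=0$, such that
$$\|L_z^{n+1}1-e^{\Lambda(z)}L_z^n1\|_1\leq C\rho^n$$
for small $z$. Step 1 above uses only the ordinary characteristic functions of the sums. These are equal to $\pi(L_{it}^n1)$, so that step remains valid.

Let $\mathcal G_k$ be the $\sigma$-algebra generated by $T^k$. For $1\leq k\leq n_j-n_{j-1}$, set $X_k'=f\circ T^{n_j-k}$, and let $\F_k'=\mathcal G_{n_j-k}$, also for $k=0$. This finite sequence is adapted and bounded, and
$$\E\big(e^{\langle z,X'_{k+1}+\cdots+X'_{k+l}\rangle}\,\big|\,\F_k'\big)=(L_z^l1)\circ T^{n_j-k}.$$
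Hence Step 2 applies to it, with constants that do not depend on $j$. Reversing the order of the Gaussian increments at most doubles the maximal error. So we obtain \eqref{blocks} for the Birkhoff sums, where now $W^{(j)}$ is independent of $\mathcal G_{n_j}$, and is measurable with respect to $\mathcal G_{n_{j-1}}$ and its own auxiliary variables.

Consequently $W^{(j)}$ is independent of $(W^{(i)})_{i>j}$. The walks $W^{(j)}$ are therefore mutually independent, and we conclude as in Step 3. $\square$

\subsection{Proof of Corollary \ref{cormix}}\label{proofmix}

We use an expansion of a kind that is classical for finitely dependent variables (see Heinrich (1982)). Assume that $|X_0|\leq1$. Fix $\ell\geq1$; the constants below do not depend on it. For $z\in\C^d$ with $|z|\leq1/(50\ell)$, let
$$D_j=S_{(j-1)\ell,\ell},\qquad\eta_j=e^{\langle z,D_j\rangle}-1,\qquad\gamma_0=1,\qquad\gamma_k=\E(\eta_1\cdots\eta_k).$$
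We have $|\eta_j|\leq2|z||D_j|\leq1/25$, $\E(D_j)=0$ and $\E|D_j|^2\leq C\ell$. Hence
$$|\gamma_k|\leq25^{-k}\min(1,C\ell|z|^2)\qquad\text{for }k\geq1.$$

The function $F(w)=1-\sum_{k\geq0}\gamma_kw^{k+1}$ differs from $1-w$ by less than $1/2$ on $\{|w|\leq3\}$. By Rouch\'e's theorem it has exactly one zero $1/\lambda(z)$ in this disc. This zero is holomorphic in $z$, real for real $z$, and $|\log\lambda(z)|\leq C\ell|z|^2$. Write $F(w)=(1-\lambda w)b(w)$. Then $1/b$ is holomorphic and bounded by $C$ on the disc, so its Taylor coefficients are at most $C3^{-k}$.

As $z\to0$ with $\ell$ fixed, $\log\lambda=\gamma_1+\gamma_2+O(|z|^3)$. So the Hessian of $\log\lambda$ at $0$ is
$$\ell\,\Sigma_\ell:=\E(D_1D_1^\top+D_1D_2^\top+D_2D_1^\top),\qquad\text{and}\qquad\|\Sigma_\ell-\Sigma\|\leq C\sum_{k>\ell}\alpha(k).$$

Now let $z=it$, $Q_n=\prod_{j\leq n}(1+\eta_j)$ and $g_n=\E_0(Q_n)=\varphi_{0,n\ell}(t)$. Note that $|Q_n|=1$ and that
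$$Q_n=\sum_{k=0}^{n-1}Q_{n-k-1}\,\eta_{n-k+1}\cdots\eta_n+\eta_1\cdots\eta_n .$$
In each term of the sum, a block of length $\ell$ separates $Q_{n-k-1}$ from the other factors. By the covariance inequality for bounded variables, $e_n=g_n-\sum_{k<n}\gamma_kg_{n-k-1}$ satisfies $\|e_n\|_1\leq C\alpha(\ell)+25^{-n}$. In terms of power series,
$$(1-\lambda w)\sum_ng_nw^n=\frac1{b(w)}\sum_ne_nw^n .$$
Comparing coefficients, we get
\begin{equation}\label{renewal}
\|g_{n+1}-\lambda(it)g_n\|_1\leq C(\alpha(\ell)+3^{-n}).
\end{equation}

If $\alpha(\ell)=0$, then \eqref{renewal} is condition \eqref{cond} for the bounded sequence $(D_j)$, and $\Sigma_\ell=\Sigma$. We apply Theorem \ref{mainth} to $(D_j)$ and fill in the Gaussian walk inside the blocks. This gives the rate $O(\log n)$.

In the general case, fix a large $n$ and take $m=\ell=\lceil A_1\log n\rceil$. We apply Proposition \ref{finite} to
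$$\tilde X_j=\ell^{-1}S_{(j-1)\ell^2,\ell^2},\quad j\leq n/\ell^2,\qquad\tilde\F_j=\F_{j\ell^2},\qquad\tilde\Lambda(z)=\ell\log\lambda(z/\ell).$$
For large $\ell$, $\tilde\Lambda$ belongs to a fixed class $\mathcal H(r,K)$, and its Hessian at $0$ is $\Sigma_\ell$. Decreasing $r$, we have $|e^{\tilde\Lambda(it)}|\leq1$ for $|t|<r$. Summing \eqref{renewal} from $m\ell$ to $2m\ell-1$ then gives \eqref{H1} with $\varepsilon=Ce^{-cm}$.

For \eqref{H2}, we use the Bernstein inequality of Merlev\`ede {\it et al.} (2009). For a bounded, centered and geometrically strongly mixing sequence, it implies that
$$\PP(|S_l|>x)\leq C\exp\Big(-\frac{cx^2}{l+x(\log l)^2}\Big)\qquad\text{for $l\geq4$ and $x>0$.}$$
With $l\leq2m^3$ and $x=m^2$, the right-hand side is at most $Ce^{-cm}$.

Proposition \ref{finite} now approximates the $S_{j\ell^2}$ by a Gaussian walk with covariance $\ell^2\Sigma_\ell$, with error $C\ell m$, outside an event of probability $Cn^Ce^{-cm}$. Multiply this walk by $\Sigma^{1/2}\Sigma_\ell^{-1/2}=\Id+O(e^{-cm})$, and fill it in inside the blocks. The sums $S_k$ move by at most $\ell^2$ inside a block. If $A_1$ is large enough, we obtain a Gaussian walk with covariance $\Sigma$ such that
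$$\PP\Big(\max_{k\leq n}|S_k-W_k|>C(\log n)^2\Big)\leq C/n .$$
It is independent of $\F_0$, and measurable with respect to $\F_n$ and auxiliary variables. Step 3 of Section \ref{proofmain}, with $4^j$ in place of $2^j$ in \eqref{blocks}, completes the proof. $\square$

\section{Normal approximation for almost Gaussian walks and auxiliary results}\label{NA}

In general $e^{m\Lambda(it)}$ is not a characteristic function. We show that it is exponentially close to one, and that the corresponding random walk is close to a Gaussian walk. The steps of this walk have size $\sqrt m$, so the classical theorem would only give an error of order $\sqrt m\log N$. We need an error of order $\log N$, up to the terms $e^{-cm}$. Results of this type for smooth, almost Gaussian summands were obtained by G\"otze and Zaitsev (2001). We give a direct proof of the form that we use. All constants in this section depend only on $d$, $r$ and $K$.

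\begin{thm}\label{thNA}
Let $\Lambda\in\mathcal H(r,K)$. There exist $r_1\in(0,r)$ and $m_0$ such that, for each $m\geq m_0$, there is a probability $\nu_m$ on $\R^d$ with
\begin{equation}\label{NA1}
\sup_{|t|\leq r_1}\big|\hat\nu_m(t)-e^{m\Lambda(it)}\big|\leq Ce^{-cm},\qquad\nu_m(|y|>Cm)\leq Ce^{-cm}.
\end{equation}
Moreover, for each $N\geq1$, one can couple i.i.d. vectors $Y_1,\dots,Y_N$ of law $\nu_m$ with i.i.d. vectors $G_1,\dots,G_N$ of law $\mathcal N(0,m\Sigma)$ in such a way that
\begin{equation}\label{NA2}
\PP\Big(\max_{k\leq N}\Big|\sum_{j=1}^k(Y_j-G_j)\Big|>Cm\Big)\leq CN^Ce^{-cm}.
\end{equation}
\end{thm}

By a linear change of variables, we assume from now on that $\Sigma=\Id$. The proof uses two lemmas. The first one is a saddle point computation in the manner of Daniels (1954).

\begin{lma}\label{density}
There exist $r_1\in(0,r)$ and $m_0$ such that, for each $M\geq m_0$, there is a probability density $p_M(x)$ proportional to $\exp(-MJ_M(x/M))$, where $J_M$ is smooth on $\R^d$ and
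\begin{gather}
\|\nabla^2J_M(y)-\Id\|\leq\tfrac12,\qquad|\nabla J_M(y)-y|\leq C(|y|^2+M^{-1}),\label{J}\\
\sup_{|t|\leq r_1}\big|\hat p_M(t)-e^{M\Lambda(it)}\big|\leq Ce^{-cM},\qquad\int|p_M*p_M-p_{2M}|\leq Ce^{-cM}.\label{semi}
\end{gather}
\end{lma}

\noindent\textbf{Proof of Lemma \ref{density}.} By Cauchy's estimates, we can choose $r_1\leq r/8$ such that $\|\nabla^2\Lambda(\zeta)-\Id\|\leq\min(1/4,C|\zeta|)$ for complex $|\zeta|\leq4r_1$. For real $z$ and $t$ with $|z|\leq r_1/2$ and $|t|\leq2r_1$, this gives
\begin{equation}\label{real}
\mathrm{Re}\,\Lambda(z+it)\leq\tfrac58|z|^2-\tfrac38|t|^2 .
\end{equation}
Let $\chi:\R^d\to[0,1]$ be smooth and even, equal to $1$ for $|t|\leq r_1$ and to $0$ for $|t|\geq2r_1$. For real $|z|\leq r_1/2$, define
$$q(x,z)=(2\pi)^{-d}\int e^{M\Lambda(z+it)-\langle z+it,x\rangle}\chi(t)\,dt,\qquad q_M(x)=q(x,0).$$
These functions are real. The function $q_M$ has Fourier transform $e^{M\Lambda(it)}\chi(t)$; in particular $\int q_M=1$.

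The exponential is holomorphic in $z+it$, so its gradient in $z$ is $-i$ times its gradient in $t$. After an integration by parts, $\nabla_zq$ is therefore given by the same integral, with $i\nabla\chi$ in place of $\chi$. On the support of $\nabla\chi$, the right-hand side of \eqref{real} is at most $-7r_1^2/32$. Integrating along the segment from $0$ to $z$, we get
\begin{equation}\label{shift}
|q(x,z)-q_M(x)|\leq Ce^{-cM}\qquad\text{whenever }\langle z,x\rangle\geq0 .
\end{equation}

For complex $|y|\leq\delta_0$, with $\delta_0$ small, the equation $\nabla\Lambda(z)=y$ has a holomorphic solution $z(y)=y+O(|y|^2)$, with $|z(y)|\leq r_1/2$. For real $y$, it is real and $\langle z(y),y\rangle\geq0$. Let
$$\Lambda^*(y)=\langle z(y),y\rangle-\Lambda(z(y))=\tfrac12\langle y,y\rangle+O(|y|^3).$$
Substituting $t=u/\sqrt M$ and using Taylor's formula, we find, for real $y$,
\begin{equation}\label{saddle}
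q(My,z(y))=(2\pi M)^{-d/2}e^{-M\Lambda^*(y)}a_M(y),
\end{equation}
where
$$a_M(y)=(2\pi)^{-d/2}\int\exp\Big(-\int_0^1(1-s)\big\langle u,\nabla^2\Lambda\big(z(y)+isu/\sqrt M\big)u\big\rangle\,ds\Big)\chi\big(u/\sqrt M\big)\,du .$$
This formula defines $a_M$ as a holomorphic function for complex $|y|<\delta_0$. The exponent has real part at most $-3|u|^2/8$, and it differs from $-|u|^2/2$ by at most $C(|y|+|u|/\sqrt M)|u|^2$. Hence $|a_M(y)-1|\leq C(|y|+M^{-1/2})$. Decreasing $\delta_0$ and increasing $m_0$, we may assume that $|a_M-1|\leq1/2$. Then $\log a_M$ and its first two derivatives are bounded on $\{|y|\leq\delta_0/2\}$, uniformly in $M$.

Let $\theta:\R^d\to[0,1]$ be smooth, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$. For $\delta\leq\min(\delta_0/4,r_1/2)$, put
$$J_M(y)=\tfrac12|y|^2+\theta(y/\delta)\Big(\Lambda^*(y)-\tfrac12|y|^2-M^{-1}\log a_M(y)\Big).$$
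Then $\|\nabla^2J_M-\Id\|\leq C\delta+C_\delta/M$, where $C$ does not depend on $\delta$. We fix $\delta$ small, and then $m_0$ large. In this way \eqref{J} holds, and $J_M(y)\geq|y|^2/4$ for $|y|\geq\delta$.

Let $\tilde p_M(x)=(2\pi M)^{-d/2}\exp(-MJ_M(x/M))$. We compare it with $q_M$.
\begin{itemize}
\item If $|x|\leq\delta M$, then $|\tilde p_M(x)-q_M(x)|\leq Ce^{-cM}$, by \eqref{shift} and \eqref{saddle}.
\item If $|x|>\delta M$, then $\tilde p_M(x)\leq e^{-|x|^2/(4M)}$. Moreover, for $z=\delta x/|x|$, \eqref{real} gives $|q(x,z)|\leq Ce^{-3\delta^2M/8}$. So $|q_M(x)|\leq Ce^{-cM}$, by \eqref{shift}.
\end{itemize}
Thus $\sup|\tilde p_M-q_M|\leq Ce^{-c_1M}$ for some $c_1>0$. Integrating by parts $d+1$ times, we also have $|q_M(x)|\leq CM^{d+1}|x|^{-d-1}$. Splitting the integral at $|x|=e^{c_1M/(2d)}$, we obtain $\int|\tilde p_M-q_M|\leq Ce^{-cM}$. Since $\int q_M=1$, the density $p_M=\tilde p_M/\int\tilde p_M$ satisfies
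$$\int|p_M-q_M|\leq Ce^{-cM}.$$
This gives the first part of \eqref{semi}.

The Fourier transform of $q_M*q_M-q_{2M}$ is $e^{2M\Lambda(it)}(\chi^2-\chi)(t)$, which is supported in $\{r_1\leq|t|\leq2r_1\}$. By \eqref{real}, its derivatives of order at most $d+1$ are bounded by $Ce^{-cM}$. Hence $|q_M*q_M-q_{2M}|(x)\leq Ce^{-cM}(1+|x|)^{-d-1}$, and the second part of \eqref{semi} follows. $\square$

\medskip

The second lemma replaces the conditional quantile transformation. It relies on the standard synchronous coupling of two Langevin diffusions.

\begin{lma}\label{langevin}
Let $H$ be a smooth function on $\R^d$ with $\|\nabla^2H-\Id\|\leq1/2$ and $|\nabla H(0)|\leq1$. Assume that, for some $\tau>0$ and $b\geq0$,
$$|\nabla H(x)-x|\leq\tau(b+|x|^2)\qquad\text{for all }x.$$
Then there is a pair $(w,g)$, where $w$ has density proportional to $e^{-H}$ and $g$ is standard Gaussian, such that
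$$\E\big(e^{|w|^2/16}\big)\leq C\qquad\text{and}\qquad\E\big(e^{\beta|w-g|/\tau}\big)\leq Ce^{\beta b}\quad\text{for }0\leq\beta\leq1/48 .$$
The constant $C$ depends only on $d$.
\end{lma}

\noindent\textbf{Proof of Lemma \ref{langevin}.} The first bound follows from
$$\tfrac14|x|^2-|x|\leq H(x)-H(0)\leq\tfrac34|x|^2+|x| .$$
Let $w_0$ and $g_0$ be independent, with the required laws. With the same Brownian motion $B$, independent of $(w_0,g_0)$, solve
$$dw_s=-\nabla H(w_s)\,ds+\sqrt2\,dB_s,\qquad dg_s=-g_s\,ds+\sqrt2\,dB_s .$$
Each of the two processes is stationary, and
$$w_t-g_t=e^{-t}(w_0-g_0)-\int_0^te^{s-t}\big(\nabla H(w_s)-w_s\big)\,ds .$$
Choose $t>0$ with $e^{-t}\leq\tau$, and let $(w,g)=(w_t,g_t)$. Then
$$\frac{|w-g|}\tau\leq|w_0|+|g_0|+b+\int_0^te^{s-t}|w_s|^2\,ds .$$
By Jensen's inequality and stationarity, the expectation of $\exp(3\beta\int_0^te^{s-t}|w_s|^2ds)$ is at most $\E(e^{3\beta|w_0|^2})\leq C$. H\"older's inequality completes the proof. $\square$

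\medskip

When $H$ depends measurably on a parameter, this construction does too.

\medskip

\noindent\textbf{Proof of Theorem \ref{thNA}.} Let $\nu_m$ have density $p_m$. By \eqref{J}, if $m_0$ is large enough and $M\geq m_0$, Lemma \ref{langevin} applies to
\begin{equation}\label{top}
H(x)=MJ_M(x/\sqrt M),\qquad\tau=C_0/\sqrt M,\qquad b=1,
\end{equation}
where $C_0$ is the constant in \eqref{J}. The vector $\sqrt M\,w$ then has density $p_M$. So \eqref{NA1} follows from \eqref{semi} and the first bound of that lemma.

To prove \eqref{NA2}, we may assume that $N=2^J$. To each dyadic block $I\subset\{1,\dots,N\}$ we attach two vectors $Y_I$ and $G_I$, going from the largest block to the singletons. We write
$$u_I=\frac{Y_I}{\sqrt{m|I|}} .$$

\medskip

\noindent\textit{Construction.} For the full block $I_0$, take the pair $(w,g)$ given by \eqref{top} with $M=Nm$. Set $Y_{I_0}=\sqrt M\,w$, $G_{I_0}=\sqrt M\,g$ and $\Delta_*=\sqrt M\,|w-g|$.

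Suppose that a generation has been constructed. Let $I$ be one of its blocks, with $m|I|=2M$ and $M\geq m$, and let $u=u_I$. Consider
$$H(x)=MJ_M\Big(\frac{u+x}{\sqrt{2M}}\Big)+MJ_M\Big(\frac{u-x}{\sqrt{2M}}\Big).$$
This function is even. By \eqref{J}, it satisfies the assumptions of Lemma \ref{langevin} with
$$\tau=\frac{C_0}{\sqrt{M/2}},\qquad b=2+|u|^2 .$$
Draw the corresponding pair $(w,g)$, independently for the different blocks of the generation, conditionally on all the previous draws. Attach to the left and right halves of $I$ the vectors
$$\tfrac12Y_I\pm\sqrt{M/2}\;w\qquad\text{and}\qquad\tfrac12G_I\pm\sqrt{M/2}\;g,$$
and set $\Delta_I=\sqrt{M/2}\,|w-g|$. Denote by $Y_j'$ and $G_j$ the vectors attached to the singletons.

\medskip

\noindent\textit{Laws.} Each $g$ is standard Gaussian conditionally on all the previous draws. So the $G_j$ are i.i.d. with law $\mathcal N(0,m\Id)$.

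Given $Y_I=y$, the vector attached to the left half of $I$ has density proportional to $p_M(x)p_M(y-x)$. Consequently, if the $Y_I$ of one generation were i.i.d. with density $p_M*p_M$, those of the next generation would be i.i.d. with density $p_M$. By \eqref{semi} and induction on the generations, the law of $(Y_1',\dots,Y_N')$ is within $CJNe^{-cm}$ of $\nu_m^{\otimes N}$ in total variation. We can therefore find i.i.d. vectors $Y_j$ of law $\nu_m$ which coincide with the $Y_j'$ outside an event of this probability.

\medskip

\noindent\textit{Error.} Let $Z_k=\sum_{j\leq k}(Y_j'-G_j)$. Then $Z_0=0$ and $|Z_N|=\Delta_*$. At the midpoint of a block $I$, the value of $Z$ differs by exactly $\Delta_I$, in norm, from the average of its values at the two ends. Hence, if $I_0\supset I_1\supset\cdots\supset I_J=\{k\}$ are the blocks containing $k$,
\begin{equation}\label{chain}
|Z_k|\leq\Delta_*+\sum_{j=0}^{J-1}\Delta_{I_j} .
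\end{equation}

Let $\kappa=1/48$ and $\beta=\kappa/(4C_0)$. Let $I'$ be a half of $I$. Since $u_{I'}=(u_I\pm w)/\sqrt2$, we have
$$|u_{I'}|^2\leq\tfrac34|u_I|^2+\tfrac32|w|^2 .$$
Denote by $\E'$ the conditional expectation given the generations down to that of $I$. Since $\Delta_I=C_0|w-g|/\tau$, the Cauchy--Schwarz inequality and Lemma \ref{langevin} give
$$\E'\big(e^{\beta\Delta_I+\kappa|u_{I'}|^2}\big)\leq e^{3\kappa|u_I|^2/4}\Big(\E'\big(e^{\kappa|w-g|/(2\tau)}\big)\,\E'\big(e^{|w|^2/16}\big)\Big)^{1/2}\leq Ce^{\kappa|u_I|^2}.$$
In the same way, $\E\big(e^{\beta\Delta_*+\kappa|u_{I_0}|^2}\big)\leq C$. Applying these bounds successively along \eqref{chain}, from $I_{J-1}$ up to $I_0$, we obtain
$$\E\big(e^{\beta|Z_k|}\big)\leq C^{J+1}\leq CN^C .$$
Markov's inequality and a union bound over $k$ yield \eqref{NA2}. $\square$

\section*{References}

{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
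\item Barrera, D., Peligrad, C. and Peligrad, M. (2016). On the functional CLT for stationary Markov chains started at a point. \emph{Stochastic Process. Appl.} 126.
\item B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. \emph{Studia Sci. Math. Hungar.} 1.
\item Berkes, I., Liu, W. and Wu, W.B. (2014). Koml\'os--Major--Tusn\'ady approximation under dependence. \emph{Ann. Probab.} 42.
\item Berkes, I. and Philipp, W. (1979). Approximation theorems for independent and weakly dependent random vectors. \emph{Ann. Probab.} 7.
\item Bougerol, P. and Lacroix, J. (1985). \emph{Products of Random Matrices with Applications to Schr\"odinger Operators}. Birkh\"auser.
\item Bowen, R. (1975). \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}. Lecture Notes in Math. 470.
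\item Cuny, C., Dedecker, J., Korepanov, A. and Merlev\`ede, F. (2020). Rates in almost sure invariance principle for quickly mixing dynamical systems. \emph{Stoch. Dyn.} 20.
\item Daniels, H.E. (1954). Saddlepoint approximations in statistics. \emph{Ann. Math. Statist.} 25.
\item Dedecker, J., Merlev\`ede, F. and Peligrad, M. (2014). A quenched weak invariance principle. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50.
\item Denker, M. and Philipp, W. (1984). Approximation by Brownian motion for Gibbs measures and flows under a function. \emph{Ergodic Theory Dynam. Systems} 4.
\item Derriennic, Y. and Lin, M. (2001). The central limit theorem for Markov chains with normal transition operators, started at a point. \emph{Probab. Theory Related Fields} 119.
\item Diaconis, P. and Fill, J.A. (1990). Strong stationary times via a new form of duality. \emph{Ann. Probab.} 18.
\item Einmahl, U. (1989). Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case. \emph{J. Multivariate Anal.} 28.
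\item G\"otze, F. and Zaitsev, A.Yu. (2001). Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions. In \emph{Asymptotic Methods in Probability and Statistics with Applications}. Birkh\"auser.
\item Gou\"ezel, S. (2010). Almost sure invariance principle for dynamical systems by spectral methods. \emph{Ann. Probab.} 38.
\item Heinrich, L. (1982). A method for the derivation of limit theorems for sums of $m$-dependent random variables. \emph{Z. Wahrsch. Verw. Gebiete} 60.
\item Hennion, H. and Herv\'e, L. (2001). \emph{Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness}. Lecture Notes in Math. 1766.
\item Karmakar, S. and Wu, W.B. (2020). Optimal Gaussian approximation for multiple time series. \emph{Statist. Sinica} 30.
\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's and the sample DF, I and II. \emph{Z. Wahrsch. Verw. Gebiete} 32 and 34.
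\item Korepanov, A. (2018). Rates in almost sure invariance principle for dynamical systems with some hyperbolicity. \emph{Comm. Math. Phys.} 363.
\item Le Page, \'E. (1982). Th\'eor\`emes limites pour les produits de matrices al\'eatoires. In Lecture Notes in Math. 928.
\item Melbourne, I. and Nicol, M. (2005). Almost sure invariance principle for nonuniformly hyperbolic systems. \emph{Comm. Math. Phys.} 260.
\item Melbourne, I. and Nicol, M. (2009). A vector-valued almost sure invariance principle for hyperbolic dynamical systems. \emph{Ann. Probab.} 37.
\item Merlev\`ede, F., Peligrad, M. and Rio, E. (2009). Bernstein inequality and moderate deviations under strong mixing conditions. In \emph{High Dimensional Probability V}. IMS Collections 5.
\item Merlev\`ede, F. and Rio, E. (2012). Strong approximation of partial sums under dependence conditions with application to dynamical systems. \emph{Stochastic Process. Appl.} 122.
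\item Merlev\`ede, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. \emph{Electron. J. Probab.} 20.
\item Parry, W. and Pollicott, M. (1990). Zeta functions and the periodic orbit structure of hyperbolic dynamics. \emph{Ast\'erisque} 187--188.
\item Philipp, W. and Stout, W. (1975). Almost sure invariance principles for partial sums of weakly dependent random variables. \emph{Mem. Amer. Math. Soc.} 161.
\item Rogers, L.C.G. and Pitman, J.W. (1981). Markov functions. \emph{Ann. Probab.} 9.
\item Young, L.-S. (1998). Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} 147.
\item Zaitsev, A.Yu. (1998). Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments. \emph{ESAIM Probab. Statist.} 2.
\end{list}}

\end{document}
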